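\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{otherth}{Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[Area integrals without smoothness]{Area integrals and admissible limits without boundary smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32A40, 32T27, 32D10, 42B25}
\keywords{Area integral, Kor\'anyi region, admissible limit, Lipschitz domain, Levi operator}

\begin{abstract}
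We prove that a pseudoconvex Lipschitz domain in $\C^n$ contains a Kor\'anyi approach region at almost every boundary point, and that Stein's admissible Fatou and area theorems hold on it. Almost everywhere, boundedness in one Euclidean cone, existence of an admissible limit and finiteness of the admissible area integrals are equivalent. More generally, a function holomorphic on an arbitrary union of cones continues analytically to a Kor\'anyi region at almost every vertex. The main step is a weak type $(1,1)$ estimate for the complex tangential curvature of a pseudoconvex Lipschitz graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, let $dV$ be Lebesgue measure on $\C^n$, and let $\sigma$ be $(2n-1)$-dimensional Hausdorff measure. A \emph{cone with vertex} $\zeta$ is a set
\[
C(\zeta,B)=\{\zeta+s(b-\zeta): b\in B,\ 0<s\le1\},
\]
where $B$ is an open ball with $\zeta\notin\overline B$. Given a unit vector $\nu$, $\gamma>1$ and $R>0$, the \emph{Kor\'anyi region} with vertex $\zeta$ is
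\[
K_{\gamma,R}(\zeta,\nu)=\Big\{\zeta+v: |\langle v,\nu\rangle|<\gamma\Big(\re\langle v,\nu\rangle-\frac{|v|^2}{2R}\Big)\Big\}.
\]
It is conical in the complex line spanned by $\nu$ and parabolic in the orthogonal directions. For $|\zeta|=1$, $\nu=-\zeta$ and $R=1$ it is the usual region $|1-\langle z,\zeta\rangle|<\frac\gamma2(1-|z|^2)$ of the unit ball.

Integration over these regions defines the area operators of the ball. Their boundedness on Bergman spaces was characterized by Lv, Pau and Wang \cite{LPW}, after work of Cohn \cite{Co} and Wu \cite{Wu} in the disc. The prototype is Lusin's area integral, which detects the points where a function has a boundary limit. The theory in the ball rests on two geometric facts: the regions fit inside the domain, and a point at depth $\delta$ belongs to the regions of a set of vertices of measure at most $C\delta^n$. We ask how much of this depends on the smoothness of the boundary.

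For harmonic functions and Euclidean cones the answer is known. The local Fatou and area theorems of Calder\'on \cite{Ca} and Stein \cite{St61} extend to Lipschitz domains, by the work of Hunt and Wheeden \cite{HW} and Dahlberg \cite{Da}. For holomorphic functions, Kor\'anyi \cite{Ko} discovered parabolic approach in the ball. Stein \cite{St72} proved the admissible Fatou theorem on $C^2$ domains, and the admissible area theorem on strictly pseudoconvex ones. Barker \cite{Ba} obtained a Calder\'on type theorem on smooth domains, and Lempert \cite{Le} treated meromorphic functions. Krantz \cite[Theorem 5]{Kr} states that, in the ball, nontangential boundedness implies admissible boundedness almost everywhere. All these results on admissible approach assume a smooth boundary. On a Lipschitz domain there may be no interior tangent ball at a typical boundary point, and it is not clear that a parabolic region can be placed in the domain at all.

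Let $\Omega$ be a bounded Lipschitz domain, and let $\zeta\in\partial\Omega$ be a point where the inner unit normal $\nu=\nu(\zeta)$ exists. The function $\varrho(v)=|\langle v,\nu\rangle|^{1/2}+|v|$ defines a translation invariant metric. The \emph{admissible regions} at $\zeta$ are the nontangential regions for this metric:
\[
\Gamma_\gamma(\zeta)=\Gamma^\Omega_\gamma(\zeta)=\{z\in\Omega:\varrho(z-\zeta)<\gamma\dist_\varrho(z,\C^n\setminus\Omega)\},\qquad\gamma>1.
\]
In the ball this family is equivalent to Kor\'anyi's. A function has an \emph{admissible limit} at $\zeta$ if it tends to the same limit as $z\to\zeta$ within every $\Gamma_\gamma(\zeta)$. Write $\partial_\nu f$ for the derivative of $f$ in the direction $\nu$, and $\nabla_Tf$ for its gradient along $\nu^\perp$. The \emph{admissible area integral} is
\begin{equation}\label{area}
S_\gamma f(\zeta)^2=\int_{\Gamma_\gamma(\zeta)}\big(\varrho^4|\partial_\nu f|^2+\varrho^2|\nabla_Tf|^2\big)\frac{dV(z)}{\varrho^{2n+2}},\qquad\varrho=\varrho(z-\zeta).
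\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex Lipschitz domain.
\begin{enumerate}
\item For almost every $\zeta\in\partial\Omega$ and every $\gamma>1$ there are $R>0$ and $\gamma'>1$ such that $K_{\gamma,R}(\zeta,\nu(\zeta))\subset\Gamma_{\gamma'}(\zeta)\subset\Omega$.
\item Let $f$ be holomorphic in $\Omega$. For almost every $\zeta\in\partial\Omega$ the following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is bounded on some cone in $\Omega$ with vertex $\zeta$;
\item[(b)] $|\nabla f(z)|^2|z-\zeta|^{2-2n}$ is integrable over some cone in $\Omega$ with vertex $\zeta$;
\item[(c)] $f$ has a finite admissible limit at $\zeta$;
\item[(d)] $S_\gamma f(\zeta)<\infty$ for every $\gamma>1$.
\end{enumerate}
\end{enumerate}
\end{theorem}

The next result has no hypothesis of regularity or pseudoconvexity. It applies at the cone points of any open set.

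\begin{theorem}\label{ext}
Let $E\subset\C^n$ be any set, and for each $\zeta\in E$ let $C(\zeta)$ be a cone with vertex $\zeta$. Let $f$ be holomorphic on $\bigcup_{\zeta\in E}C(\zeta)$. Then for almost every $\zeta\in E$ there are a domain $D\supset C(\zeta)$ and a unit vector $\nu$, with $\re\langle z-\zeta,\nu\rangle>0$ on $C(\zeta)$, such that:
\begin{enumerate}
\item $f|_{C(\zeta)}$ extends holomorphically to $D$;
\item for every $\gamma>1$, $D$ contains $K_{\gamma,R}(\zeta,\nu)$ for some $R>0$.
\end{enumerate}
If $f$ is bounded on each cone, we may also arrange that the extension has a limit at $\zeta$ within these regions, and that its area integral \eqref{area} over them is finite.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] Any pseudoconvex open subset of $\C^n$ contains a Kor\'anyi region at almost every point at which it contains a cone.
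\item[(b)] Let $X$ be a closed complex hypersurface in $\Omega$. At almost every $\zeta\in\partial\Omega$, either $X$ meets every cone in $\Omega$ with vertex $\zeta$, or $X$ avoids every $\Gamma_\gamma(\zeta)$ near $\zeta$.
\item[(c)] Let $f$ be meromorphic in $\Omega$. At almost every $\zeta\in\partial\Omega$, either $f$ has an admissible limit in $\C\cup\{\infty\}$, or $f$ has dense range on every cone in $\Omega$ with vertex $\zeta$.
\end{enumerate}
\end{corollary}

The heart of the matter is Theorem \ref{main}(1). For convex domains it follows from Alexandrov's theorem on second derivatives of convex functions. We deduce it from a weak type estimate, Theorem \ref{weak}, whose proof uses an obstacle problem for the Levi operator, three exact integral identities, and volume preserving complex tangential flows. Viscosity solutions of the Levi equation, its elliptic regularization and its expression through nonlinear vector fields appear in \cite{SlT,CLM}. An obstacle problem replaces the Calder\'on--Zygmund decomposition in the work of Ouyang, Spector and Stockdale \cite{OSS} on Riesz transforms, and it plays the same role here. Our results hold almost everywhere; we do not obtain global $L^q(\partial\Omega)$ bounds for area operators on Lipschitz domains.

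Section \ref{pre} contains known results and a reduction to graphs. The weak type estimate is proved in Section \ref{est}, and the results above in Section \ref{proofs}.

\medskip
\textit{Conventions.} We write $A\lesssim B$ if $A\le CB$ with a constant independent of the relevant variables, and $A\asymp B$ if also $B\lesssim A$. In $\C^n$, ``almost every'' refers to $\sigma$. In the parameter space of a graph it refers to Lebesgue measure, denoted by $|\cdot|$. We always assume $0<\eps\le10^{-3}$.

\section{Preliminaries}\label{pre}

\subsection{Hulls of families of cones}
On a star-shaped domain every holomorphic function is a locally uniform limit of polynomials \cite{EK}. This has the following classical consequence.

\begin{otherth}\label{star}
Let $U$ be a bounded domain, star-shaped with respect to every point of a ball $B$, and let $\widehat U$ be the union of the polynomial hulls of its compact subsets. Then $\widehat U$ is a bounded pseudoconvex domain, star-shaped with respect to every point of $B$. Every holomorphic function on $U$ extends to $\widehat U$ with the same supremum norm, and $\widehat U$ lies in every pseudoconvex open set containing $U$.
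\end{otherth}

Indeed, polynomial hulls commute with affine maps, and polynomials converging on a compact set converge on its hull. The last assertion follows from the solution of the Levi problem. Note that $\widehat U$ contains $C(z,B)$ for every $z\in\partial\widehat U$, so it is a Lipschitz domain. The same is true of $U$.

Any family of cones splits into countably many subfamilies, each of which is uniformly bounded and has a ball common to all its members. Since cones are convex, Theorem \ref{star} applies to the union $U_j$ of each subfamily. We call the $\widehat U_j$ the \emph{hulls} of the family. Every vertex lies in the closure of one of them. If $f$ is bounded on each cone, we split further so that $f$ is bounded on each $U_j$.

\subsection{Graph domains}
Write $z=(w,\xi)\in\C\times\C^{n-1}$, $w=x+iy$, $p=(x,\xi)$ and $\B_r=\{p:|p|<r\}$. An \emph{$\eps$-graph domain} is a \emph{pseudoconvex} domain
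\[
G=\{z: p\in\B_4,\ H(z)>0\},\qquad H(z)=y-\phi(p),
\]
where $\phi$ is $\eps$-Lipschitz and $\phi(0)=0$. Put $G^\flat=G\cap\{y<4\}$ and $\zeta(p)=(x+i\phi(p),\xi)$. We often use the inequality
\begin{equation}\label{lip}
|H(z+(a,0))-H(z)-\im a|\le\eps|\re a|.
\end{equation}

\begin{lemma}\label{normal}
Let $D$ be a bounded pseudoconvex Lipschitz domain and fix $\eps$. There are countably many $\eps$-graph domains $G$, each in coordinates obtained by a translation, a unitary map and a dilation, such that $G^\flat\subset D$ and the sets $\zeta(\B_1)$ cover almost all of $\partial D$.
\end{lemma}

\begin{proof}
If $\partial D$ has a tangent plane at $\zeta$, then $D$ contains cones at $\zeta$ with opening as close to a half-space as we wish. So we can choose balls $B$ and $W\ni\zeta$, a unit vector $e$ and $r>0$, all from a fixed countable family, such that $C(\zeta,B)\subset D$ and
\[
z+v\in C(z,B)\quad\text{whenever }z\in W,\quad 0<|v|\le r,\quad\re\langle v,e\rangle\ge\eps|v|/2.
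\]
Let $E$ be the set of points with the same data, and let $U=\bigcup_{\zeta\in E}C(\zeta,B)$. Then $\widehat U\subset D$ and $E\subset\partial\widehat U$. Since $\widehat U$ is star-shaped with respect to $B$, near each point of $E$ it is the region above an $\eps$-Lipschitz graph in the direction $e$. Send $e$ to $(i,0)$ and dilate. The resulting $G$ is pseudoconvex because pseudoconvexity is a local property of the boundary. Countably many such pieces cover $E$.
\end{proof}

\begin{lemma}\label{minp}
Let $W\subset\C$ be a bounded domain. Let $A:\overline W\to\{z:p\in\B_4\}$ be continuous, and holomorphic in $W$. Then $H\circ A$ attains its minimum on $\partial W$.
\end{lemma}

\begin{proof}
The disc $A+(it,0)$ lies in $G$ for large $t$, and its boundary lies in $G$ for all $t>-\min_{\partial W}H\circ A$. By the continuity principle the whole disc lies in $G$ for all such $t$.
\end{proof}

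If $\phi$ is differentiable at $p\in\B_1$, the complex tangent hyperplane at $\zeta(p)$ is $\{(L_ph,h):h\in\C^{n-1}\}$, where
\[
L_ph=\frac{2i\,\partial_\xi\phi(p)\cdot h}{1-i\phi_x(p)},\qquad|L_p|\le\eps.
\]
We call $(a,h)$ the \emph{$p$-coordinates} of $z=\zeta(p)+(L_ph+a,h)$. The inner normal $\nu$ at $\zeta(p)$ satisfies
\begin{equation}\label{nu}
\langle z-\zeta(p),\nu\rangle=-\frac{i+\phi_x(p)}{\sqrt{1+|\nabla\phi(p)|^2}}\,a.
\end{equation}
Define
\[
\chi_p(h)=-H\big(\zeta(p)+(L_ph,h)\big),\qquad\Theta(p)=\max\Big\{1,\sup_{0<|h|<1}\frac{\chi_p(h)}{|h|^2}\Big\}.
\]
Thus $\chi_p$ is the height of the boundary above its complex tangent hyperplane. We put $\Theta=\infty$ where $\phi$ is not differentiable. By \eqref{lip},
\begin{equation}\label{para}
H(z)\ge\im a-\eps|\re a|-\Theta(p)|h|^2,\qquad|a|,|h|<1.
\end{equation}

\subsection{Approach regions}
Replacing $\varrho$ by an equivalent metric, or dilating, changes the regions $\Gamma_\gamma$ only through the value of $\gamma$. A small $\varrho$-ball of radius $r$ is a circular set of volume $\asymp r^{2n+2}$. The triangle inequality gives
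\begin{equation}\label{ball}
z\in\Gamma_\gamma(\zeta),\quad\varrho(z'-z)<\frac{\varrho(z-\zeta)}{2\gamma}\quad\Longrightarrow\quad z'\in\Gamma_{3\gamma}(\zeta).
\end{equation}
On $K_{\gamma,R}(\zeta,\nu)$ we have $\varrho(z-\zeta)^2\asymp\re\langle z-\zeta,\nu\rangle$. Moreover, for small $c=c(\gamma,R)$, the $\varrho$-ball about such a point $z$ of radius $c\varrho(z-\zeta)$ lies in $K_{2\gamma,2R}(\zeta,\nu)$. Hence
\begin{equation}\label{KG}
K_{2\gamma,2R}(\zeta,\nu)\subset\Omega\quad\Longrightarrow\quad K_{\gamma,R}(\zeta,\nu)\subset\Gamma^\Omega_{\gamma'}(\zeta)\ \text{ for some }\gamma'.
\end{equation}

\subsection{Two tools from real analysis}
The first is due to Dahlberg \cite{Da}, and the second is Wiener's dominated ergodic theorem \cite{Wi}.

\begin{otherth}\label{dahl}
Let $f$ be harmonic in a bounded Lipschitz domain $D$, and put $I=\int_D|\nabla f|^2\dist(\cdot,\partial D)\,dV$. If $f$ is bounded, then $I<\infty$. If $I<\infty$, then $f$ has finite nontangential limits almost everywhere on $\partial D$.
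\end{otherth}

\begin{otherth}\label{erg}
If $\Phi_t$ is a measure preserving flow, then $g^*=\sup_{s>0}\frac1s\int_0^s|g\circ\Phi_t|\,dt$ satisfies $\|g^*\|_2\le2\|g\|_2$.
\end{otherth}

\section{The weak type estimate}\label{est}

\begin{theorem}\label{weak}
For every $\eps$-graph domain and every $\lambda>0$,
\[
|\{p\in\B_1:\Theta(p)>\lambda\}|\le C_n/\lambda.
\]
\end{theorem}

The decay is optimal, as $\phi=\eps|\re\xi_1|$ shows. We first take $n=2$. In that case the proof uses only the part of $G$ lying over $\B_3$.

\subsection{The Levi operator}
For a real $C^2$ function $u(x,\xi)$ on $\R\times\C$ put
\[
\theta=u_x,\qquad m=1+i\theta,\qquad b=\frac{iu_\xi}{\bar m},\qquad Z=\partial_\xi+b\,\partial_x,\qquad w=x+iu,
\]
and
\[
\kappa=\kappa[u]=|m|^{-2}\big(u_{\xi\bar\xi}+b\,u_{x\bar\xi}+\bar b\,u_{x\xi}+|b|^2u_{xx}\big).
\]
The bracket is the Hessian of $u$ evaluated on $(Z,\bar Z)$. So $\kappa[u]$ is a degenerate elliptic quasilinear operator whose coefficients depend only on $\nabla u$, and $\kappa[u]+\eta u_{xx}$ is elliptic for $\eta>0$. The field $\bar mZ=\bar m\partial_\xi+iu_\xi\partial_x$ has zero divergence. Also
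\begin{equation}\label{alg}
Zw=2b,\qquad\bar Zw=0,\qquad\bar Zm=-m\bar b_x,\qquad\bar Zb=im\kappa.
\end{equation}
The first two formulas are immediate, and the third says that $m\bar Z$ has zero divergence. The fourth follows by applying $\bar Z$ to $\bar mb=iu_\xi$.

Let $T=\R^3/8\mathbb Z^3$, with coordinates $(x,\xi)$.

\begin{lemma}\label{ident}
For every real $u\in C^2(T)$,
\[
\int_T(1-\theta^2)\kappa=0,\qquad\int_T\kappa\,u_{xx}=\int_T|b_x|^2,\qquad\int_T|Zb|^2=\int_T|\bar Zb|^2.
\]
\end{lemma}

\begin{proof}
Since $m\bar Z$ has zero divergence, $0=\int m\bar Zb=i\int m^2\kappa$. This gives the first identity.

Put $\ell=\log m$. The Jacobian $b_{\bar\xi}\ell_x-b_x\ell_{\bar\xi}$ has integral zero. By \eqref{alg} it equals $(\bar Zb)\ell_x-b_x\bar Z\ell=-\kappa u_{xx}+|b_x|^2$, which gives the second identity.

Let $J$ denote the Jacobian determinant of three functions with respect to $(\partial_\xi,\partial_{\bar\xi},\partial_x)$. It is unchanged if we use the frame $(Z,\bar Z,\partial_x)$ instead. In that frame $dw-2b\,d\xi$ has components $(0,0,m)$, so
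\[
J(b,\bar b,w)-J(b^2,\bar b,\xi)=m\big(|Zb|^2-|\bar Zb|^2\big).
\]
Both Jacobians have integral zero, because $b$ is periodic and $dw$, $d\xi$ are closed periodic forms. Taking real parts gives the third identity.
\end{proof}

\subsection{An obstacle problem}
Suppose that $u$ is $C^2$ and $u-\phi$ has a local minimum at $p$. Then $\kappa[u](p)\ge0$. To see this, normalize $u(p)=\phi(p)$. By Taylor's formula there is $q\in\C$ such that, along the disc $A(\tau)=\zeta(p)+(2b(p)\tau+q\tau^2,\tau)$,
\[
y-u=-|m(p)|^2\kappa[u](p)\,|\tau|^2+o(|\tau|^2).
\]
If $\kappa[u](p)<0$, then $H\circ A$ has a strict local minimum at $0$, contrary to Lemma \ref{minp}.

Fix a smooth periodic function $g$ with $|\nabla g|\le5\eps$ and $|\nabla^2g|\le C$, equal to $-\eps$ on $\B_1$ and to $3\eps$ on $[-4,4]^3\setminus\B_2$. Define $\psi$ on $T$ by $\psi=\max\{\phi,g\}$ on $\B_3$ and $\psi=g$ elsewhere. Then $\psi$ is $5\eps$-Lipschitz, $\psi=\phi$ on $\B_1$, and $\psi\ge\phi$ on $\B_3$. If $u-\psi$ has a local minimum at $p$, then so does $u-\phi$ or $u-g$. Hence there is an absolute constant $K>0$ such that
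\begin{equation}\label{visc}
u-\psi\text{ has a local minimum at }p\quad\Longrightarrow\quad\kappa[u](p)\ge-K.
\end{equation}

\begin{lemma}\label{obst}
For $\lambda\ge1$ and $0<\eta<1$ there is $u\in C^2(T)$ with $|\nabla u|\le5\eps$, $u\ge\psi-\eta$, and
\[
|\{u>\psi+\eta\}|\le\frac C\lambda,\qquad\int_T\big(|Zb|^2+|\bar Zb|^2\big)\le C\lambda,
\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
Choose a smooth strictly increasing $F:\R\to(-K-2,\lambda+1)$ with $F(0)=-K-1$ and $F(\eta)=\lambda$. We solve
\begin{equation}\label{pde}
\kappa[u]+\eta u_{xx}=F(u-\psi)\quad\text{on }T.
\end{equation}

Write the left side as $\sum a_{jk}(\nabla u)u_{jk}$. For $v\in C^{1,\alpha}(T)$ let $\mathcal Tv\in C^{2,\alpha}(T)$ be the solution $u$ of the linear equation $\sum a_{jk}(\nabla v)u_{jk}-u=F(v-\psi)-v$. The map $\mathcal T$ is continuous and compact on $C^{1,\alpha}(T)$. If $u=t\mathcal Tu$ with $0\le t\le1$, then
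\[
\kappa[u]+\eta u_{xx}=(1-t)u+tF(u-\psi).
\]
The maximum principle bounds $|u|$ independently of $t$. Suppose that, for some vector $k$, the maximum of $u(\cdot+k)-u$ exceeds $5\eps|k|$ and is attained at $p$. The gradients of $u$ at $p+k$ and $p$ agree and the Hessians are ordered, so the left side of the equation is no larger at $p+k$ than at $p$. The right side is strictly larger, a contradiction. Thus $|\nabla u|\le5\eps$. The interior H\"older estimate for gradients \cite[Theorem 13.6]{GT} now bounds $u$ in $C^{1,\alpha}$, for some $\alpha$ independent of $t$. With this $\alpha$, the Leray--Schauder theorem \cite[Theorem 11.3]{GT} gives a solution of \eqref{pde}.

Next let $(x,\xi,s)$ maximize
\[
\psi(x+s,\xi)-\frac{s^2}{2\eta}-u(x,\xi),
\]
and put $p=(x,\xi)$. Varying $p$ with $s$ fixed gives $\kappa[u](p)\ge-K$, by \eqref{visc}. Varying $x$ with $x+s$ fixed gives $u_{xx}(p)\ge-1/\eta$. So $F(u(p)-\psi(p))\ge F(0)$, that is, $u(p)\ge\psi(p)$. The maximum is therefore at most $5\eps|s|-s^2/(2\eta)\le\eta$. Comparing with $s=0$, we get $u\ge\psi-\eta$ everywhere.

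Finally put $\rho=F(u-\psi)$. Since $(1-\theta^2)u_{xx}$ is an $x$-derivative, Lemma \ref{ident} gives $\int(1-\theta^2)\rho=0$. As $\rho>-K-2$ and $1-\theta^2\ge1/2$, it follows that $\int|\rho|\le C$. This implies $|\{u>\psi+\eta\}|\le C/\lambda$ and $\int\rho^2\le C\lambda$. By Lemma \ref{ident} again,
\[
\int\rho^2=\int\kappa^2+2\eta\int|b_x|^2+\eta^2\int u_{xx}^2\ge\int\kappa^2,\qquad\int|Zb|^2=\int|\bar Zb|^2=\int|m|^2\kappa^2.
\]
This proves the last estimate.
\end{proof}

\subsection{Proof of Theorem \ref{weak} for $n=2$}
Fix $\lambda\ge1$ and take $u$ from Lemma \ref{obst}. For $j\in\mathbb Z/16\mathbb Z$ put $\omega_j=e^{2\pi ij/16}$ and
\[
X_j=\omega_j\bar mZ+\bar\omega_jm\bar Z.
\]
These are real $C^1$ vector fields with zero divergence, so their flows preserve measure on $T$. By \eqref{alg},
\begin{equation}\label{flow}
X_j\xi=\omega_j\bar m,\qquad X_jw=2b\,X_j\xi.
\end{equation}
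Let $M_j$ be the maximal function of $X_jb$ along the flow of $X_j$. Theorem \ref{erg} and Lemma \ref{obst} give $\|M_j\|_2^2\le C\lambda$. Hence the set
\[
A_\eta=\{p\in\B_1:u(p)\le\psi(p)+\eta,\ M_j(p)\le\lambda\text{ for all }j\}
\]
satisfies $|\B_1\setminus A_\eta|\le C/\lambda$.

Fix $p\in A_\eta$. Put $\ell=2b(p)$ and $\chi(h)=-H(\zeta(p)+(\ell h,h))$. Since $|\ell|\le5\eps$, we have $\chi(h)\le|h|$ for $|h|<1$. We claim that
\begin{equation}\label{claim}
\chi(h)\le2\eta+10\lambda|h|^2,\qquad|h|<1.
\end{equation}
Put $r=1/(3\lambda)$. For $|h|\ge r$ we have $\chi(h)\le3\lambda|h|^2$, so only $|h|<r$ matters.

Follow the flow of $X_j$ from $p$, and let $h_j(s)$ be the increment of $\xi$ at time $s\ge0$. By \eqref{flow}, $h_j(s)=\omega_j(s+i\beta_j(s))$ with $\beta_j(0)=0$ and $|\beta_j'|\le5\eps$. So $|h_j(s)|\ge s$, $|h_j|$ is increasing, and $|\arg(\bar\omega_jh_j)|\le5\eps$. Since $M_j(p)\le\lambda$, along the same curve $|b(s)-b(0)|\le\lambda s$. Thus \eqref{flow} gives
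\[
|w(s)-w(0)-\ell h_j(s)|\le2\lambda s^2.
\]
While $|h_j(s)|\le r$, the point $(w(s),\xi+h_j(s))$ lies on the graph of $u$ over $\B_3$, where $H\ge-\eta$. Also $|u(p)-\phi(p)|\le\eta$. It follows from \eqref{lip} that
\begin{equation}\label{arcs}
\chi(h)\le2\eta+3\lambda|h|^2
\end{equation}
on the arcs $h_j$. The same bound holds on the circle $|h|=r$.

We now use a Phragm\'en--Lindel\"of argument. Let $W_j$ be the part of the disc $|h|<r$ that lies between the arcs $h_{j-1}$ and $h_{j+1}$ and contains the direction $\omega_j$. These domains cover the punctured disc, and $|\arg(\bar\omega_jh)|\le\pi/8+5\eps<\pi/6$ on $W_j$. Consider
\[
A(h)=\zeta(p)+(\ell h+a(h),h),\qquad a(h)=9i\lambda\bar\omega_j^2h^2.
\]
On $\overline W_j$ this disc lies over $\B_3$, and $\im a-\eps|a|\ge4\lambda|h|^2$. By \eqref{lip} and \eqref{arcs}, $H\circ A\ge-2\eta$ on $\partial W_j$. Lemma \ref{minp} gives the same bound in $W_j$. Hence $\chi(h)\le2\eta+(1+\eps)|a(h)|$ there, and \eqref{claim} follows.

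Let $A_*$ be the set of points belonging to infinitely many $A_{1/k}$. Then $|\B_1\setminus A_*|\le C/\lambda$. For $p\in A_*$, pass to a subsequence along which the slopes in \eqref{claim} converge to some $\ell$. We obtain
\[
-H(\zeta(p)+(\ell h,h))\le10\lambda|h|^2,\qquad|h|<1.
\]
If $\phi$ is differentiable at $p$, the linear part of the left side must vanish, which forces $\ell=L_p$. Thus $\Theta\le10\lambda$ almost everywhere on $A_*$. \qed

\subsection{Proof of Theorem \ref{weak} for $n>2$}
Let $S$ be the unit sphere of $\C^{n-1}$, with normalized measure $dv$. For $v\in S$ define $\Theta_v(p)$ like $\Theta(p)$, but using only $h\in\C v$. Apply the case $n=2$ to the slices of $G$ by the planes $\C\times(\xi+\C v)$. A slice of $\B_4$ that meets $\B_1$ is a ball of radius greater than $3$, so this is legitimate. By Fubini's theorem, $|\{\Theta_v>\lambda\}|\le C/\lambda$ uniformly in $v$. Since $L^{2,\infty}$ is normable, the function
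\[
\Lambda(p)=\int_S\Theta_v(p)^{1/2}\,dv
\]
satisfies $|\{\Lambda^2>\lambda\}|\le C/\lambda$. It remains to show that $\Theta\le C\Lambda^2$.

Fix $p$ and $0<t<1$. The set $O=\{|h|<1:\chi_p(h)<t\}$ is the intersection of a ball with an affine slice of $G$, so it is pseudoconvex. Let $e^{-N(v)}$ be the largest $r$ such that $\tau v\in O$ for $|\tau|<r$. This is the boundary distance in the $\tau$ direction, at $(v,0)$, of the pseudoconvex set $\{(v,\tau):\tau v\in O\}$. Hence $N$ is plurisubharmonic on $\C^{n-1}$. It satisfies $N(\tau v)=N(v)+\log|\tau|$, and $N(v)\le\frac12\log(\Theta_v(p)/t)$ on $S$.

Let $M=N(v_0)$ be the maximum of $N$ on $S$. Majorizing $N-M\le0$ by its Poisson integral at $v_0/2$, we get $-\log2\le c_n\int_S(N-M)\,dv$. By Jensen's inequality, $M\le C+\log(\Lambda(p)/\sqrt t)$. So $O$ contains the ball of radius $c\sqrt t/\Lambda(p)$. This gives $\chi_p(h)\le C\Lambda(p)^2|h|^2$ whenever the right side is less than $1$. In the other case the inequality is trivial, since $\chi_p(h)\le|h|<1$. \qed

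\section{The proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By \eqref{KG} it is enough to show, for a fixed $\gamma$, that $K_{\gamma,R}(\zeta,\nu)\subset\Omega$ for almost every $\zeta$ and some $R$. Apply Lemma \ref{normal} with $\eps\le1/(4\gamma)$. By Theorem \ref{weak}, almost every $\zeta\in\partial\Omega$ is a point $\zeta(p)$ of one of the graphs, with $\Theta(p)<\infty$. Where both normals exist they agree, because $G^\flat\subset\Omega$. If $z\in K_{\gamma,R}(\zeta,\nu)$ has $p$-coordinates $(a,h)$, then $|z-\zeta|<2R$, and \eqref{nu} gives
\[
\im a+\eps|a|>\frac{|a|}{2\gamma}+\frac{|h|^2}{2R}.
\]
For $R\le1/(4\Theta(p))$, inequality \eqref{para} shows that $z\in G^\flat$.
\end{proof}

We separate the proof of part (2) into several steps. Until Theorem \ref{both}, $G$ is an $\eps$-graph domain and $E_\lambda=\{p\in\B_1:\Theta(p)\le\lambda\}$. Constants may depend on $\lambda$. At $\zeta(p)$ we use the metric
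\[
\varrho_p(L_ph+a,h)=\max\{|a|^{1/2},|h|\},
\]
which is equivalent to $\varrho$ on bounded sets, by \eqref{nu}. The $\varrho_p$-ball of radius $r$ about $\zeta(p)$ projects onto the box
\[
Q(p,r)=\{(x',\xi'):|\xi'-\xi|<r,\ |x'-x-\re L_p(\xi'-\xi)|<r^2\},\qquad|Q(p,r)|=c_nr^{2n}.
\]
The slopes $L_p$ are a priori only measurable. Pseudoconvexity makes the boxes compatible with each other.

\begin{lemma}\label{engulf}
Let $p,p'\in E_\lambda$ and $r\le1/20$. If $Q(p,r)\cap Q(p',r)\ne\emptyset$, then
\[
|L_{p'}-L_p|\le Cr,\qquad\varrho_p(\zeta(p')-\zeta(p))\le Cr,\qquad Q(p',r)\subset Q(p,Cr).
\]
\end{lemma}

\begin{proof}
Put $\Delta=L_{p'}-L_p$, and let $(a',h')$ be the $p$-coordinates of $\zeta(p')$. A point with $p$-coordinates $(a,h)$ has $p'$-coordinates
\begin{equation}\label{change}
\big(a-a'-\Delta(h-h'),\ h-h'\big).
\end{equation}
Since the boxes meet, $|h'|<2r$ and $|\re a'|\le2r^2+|\Delta|r$. Since $H(\zeta(p'))=0$, inequality \eqref{para} gives $\im a'\le\eps|\re a'|+4\lambda r^2$. Now apply \eqref{para} at $p'$ to the point with $p$-coordinates $(0,h)$, where $|h|=10r$. We get
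\[
\chi_p(h)\le\im(\Delta h)+(2+14\eps)|\Delta|r+Cr^2.
\]
Choose a unit vector $v$ with $\Delta v=-i|\Delta|$. For $|\tau|=1$ and $\re\tau\ge1/2$ it follows that
\[
\chi_p(10r\tau v)\le-2|\Delta|r+Cr^2.
\]
On the whole unit circle we have $\chi_p(10r\tau v)\le100\lambda r^2$.

By Runge's theorem there is a fixed polynomial $P$ with $|P|\le1$ on the unit disc, $P(0)=-ic$ for some $c>0$, and $\im P\ge|\re P|$ on the arc $\{|\tau|=1,\ \re\tau\le1/2\}$. Let $A(\tau)$ be the point with $p$-coordinates $(|\Delta|rP(\tau),10r\tau v)$. By \eqref{lip}, $H\circ A\ge-Cr^2$ on both arcs of the unit circle. Lemma \ref{minp} gives $-c|\Delta|r=H(A(0))\ge-Cr^2$, so $|\Delta|\le Cr$.

Consequently $|\re a'|\le Cr^2$ and $\im a'\le Cr^2$. Applying \eqref{para} at $p'$ to $\zeta(p)$ gives $\im a'\ge-Cr^2$. The remaining assertions follow from \eqref{change}.
\end{proof}

The lemma has two consequences. First, the Vitali covering argument applies to boxes centered on $E_\lambda$. Their centered maximal operator is therefore of weak type $(1,1)$, and for every measurable $E\subset E_\lambda$,
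\begin{equation}\label{dens}
|Q(p,r)\setminus E|=o(r^{2n})\quad\text{as }r\to0,\text{ for almost every }p\in E.
\end{equation}
Second, for every point $z$ and $r\le1/20$,
\begin{equation}\label{shadow}
|\{p\in E_\lambda:\varrho_p(z-\zeta(p))<r\}|\le Cr^{2n},
\end{equation}
because all the corresponding boxes $Q(p,r)$ contain the projection of $z$. This replaces the estimate for the set of vertices in the ball mentioned in the introduction.

\begin{proposition}\label{compare}
Let $\Omega\supset G^\flat$ be a bounded Lipschitz domain. For almost every $p\in\B_1$ with $\zeta=\zeta(p)\in\partial\Omega$, and every $\gamma$, the part of $\Gamma_\gamma^\Omega(\zeta)$ near $\zeta$ lies in $\Gamma^G_{3\gamma}(\zeta)$.
\end{proposition}

\begin{proof}
Let $E$ be the set of $p\in E_\lambda$ such that $\zeta(p)-(it,0)\notin\Omega$ for $0\le t\le1/\lambda$. At almost every contact point the two boundaries have a common tangent plane. So by Theorem \ref{weak}, almost every $p$ under consideration belongs to $E$ for some $\lambda$. Fix $p\in E$ satisfying \eqref{dens}.

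Let $z\in\Gamma^\Omega_\gamma(\zeta)$ have $p$-coordinates $(a,h)$, and put $r=\varrho_p(z-\zeta)$. Fix a small $\eta>0$. If $r$ is small enough, \eqref{dens} provides $p'\in E\cap Q(p,2r)$ such that the $p$-coordinates $(a',h')$ of $\zeta(p')$ satisfy
\[
|h'-h|<\eta r,\qquad|\re(a'-a)|<\eta^2r^2.
\]
By Lemma \ref{engulf}, $|a'|\le Cr^2$ and $|L_{p'}-L_p|\le Cr$.

The $\varrho_p$-ball of radius $r/\gamma$ about $z$ lies in $\Omega$. So $\Omega$ contains the points with $p$-coordinates $(\re a'+is,h')$, where $|s-\im a|<r^2/(2\gamma^2)$. These points lie on the vertical line through $\zeta(p')$, within distance $Cr^2$ of it. Since $p'\in E$, they lie above $\zeta(p')$, and hence $\im(a-a')\ge r^2/(2\gamma^2)$. Now \eqref{para} at $p'$ and \eqref{change} give
\[
H(z)\ge\Big(\frac1{2\gamma^2}-C\eta\Big)r^2>0,
\]
provided $\eta$ was chosen small in terms of $\gamma$ and $\lambda$.

Thus every $\Gamma_\gamma^\Omega(\zeta)$ lies in $G$ near $\zeta$. Apply this with $3\gamma$ in place of $\gamma$. By \eqref{ball}, the $\varrho_p$-ball of radius $r/(2\gamma)$ about $z$ then lies in $G$, as required.
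\end{proof}

\begin{proposition}\label{limit}
Let $f$ be bounded and holomorphic on $G^\flat$. For almost every $p\in\B_1$ and every $\gamma$, $f$ has a limit at $\zeta(p)$ within $\Gamma^G_\gamma(\zeta(p))$, and the integral \eqref{area} over the part of this region near $\zeta(p)$ is finite.
\end{proposition}

\begin{proof}
By Theorem \ref{dahl}, $f$ has vertical limits almost everywhere, and $|\partial_wf|^2H$ is integrable over $G'=\{z\in G:p\in\B_2,\ y<2\}$. Write $\varrho=\varrho_p(z-\zeta(p))$ and $\Gamma_\gamma=\Gamma_\gamma^G(\zeta(p))\cap\{\varrho<1/20\}$. If $z\in\Gamma_\gamma$, then $\varrho<\gamma H(z)^{1/2}$, because $z-(iH(z),0)\notin G$. Fubini's theorem and \eqref{shadow}, summed over dyadic values of $r$, give
\[
\int_{E_\lambda}\int_{\Gamma_\gamma}|\partial_wf|^2\varrho^{2-2n}\,dV\,dp\lesssim\int_{G'}|\partial_wf|^2H\,dV<\infty.
\]
By Theorem \ref{weak}, for almost every $p$ we have $\Theta(p)<\infty$, the vertical limit exists, and the inner integral is finite for every $\gamma$. Fix such a $p$, and regard $f$ as a function of the $p$-coordinates $(a,h)$. Then $\partial_af=\partial_wf$.

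Let $\Gamma_{\gamma,j}=\Gamma_\gamma\cap\{2^{-j-1}\le\varrho<2^{-j}\}$, for $j\ge5$. Cauchy's estimates on the balls in \eqref{ball} show that, for every $\gamma$, the numbers
\[
e_j(\gamma)=\sup_{\Gamma_{\gamma,j}}\big(\varrho^2|\partial_af|+\varrho^3|\nabla_h\partial_af|\big)
\]
are square summable.

Let $z\in\Gamma_{\gamma,j}$ with $j$ large, and put $r=\varrho(z)$. Let $z_t=z+(it,0)$ for $0\le t\le t_0=10^{-4}$. Since $G$ is invariant under upward translations, the $\varrho_p$-distance from $z_t$ to the complement of $G$ is at least $r/\gamma$. By \eqref{para} it is also at least $c\sqrt t$ when $t\ge C_1r^2$, for a suitable $C_1$. On the other hand $\varrho(z_t)\le r+\sqrt t$. Hence $z_t\in\Gamma_{\gamma'}$ for a fixed $\gamma'$, and $\varrho(z_t)\asymp r+\sqrt t$. The points $z_{t_0}$ stay in a compact subset of $G^\flat$, so
\[
|\nabla_hf(z)|\le C+\int_0^{t_0}|\nabla_h\partial_af(z_t)|\,dt\lesssim1+\sum_{5\le k\le j+C}2^ke_k(\gamma').
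\]
By Young's inequality for sequences, the numbers
\[
s_j(\gamma)=\sup_{\Gamma_{\gamma,j}}\big(\varrho^2|\partial_af|+\varrho|\nabla_hf|\big)
\]
are square summable for every $\gamma$. Since $\Gamma_{\gamma,j}$ has volume $\lesssim2^{-j(2n+2)}$, the area integral is finite.

Finally take $t=C_1r^2$. Join $z$ vertically to $z_t$, and then by a segment to $\zeta(p)+(it,0)$. By \eqref{para} the segment also lies in a fixed $\Gamma_{\gamma'}$, with $\varrho\asymp r$. Along the whole path $a$ moves by $O(r^2)$ and $h$ by $O(r)$. Therefore
\[
|f(z)-f(\zeta(p)+(it,0))|\lesssim\sum_{|k-j|\le C}s_k(\gamma')\longrightarrow0\qquad(j\to\infty),
\]
and $f$ tends to its vertical limit.
\end{proof}

Applying Lemma \ref{normal} to $D$ and then the two propositions, we obtain the following.

\begin{theorem}\label{both}
Let $D\subset\Omega$ be bounded Lipschitz domains, with $D$ pseudoconvex, and let $f$ be bounded and holomorphic on $D$. For almost every $\zeta\in\partial D\cap\partial\Omega$ and every $\gamma$, the part of $\Gamma_\gamma^\Omega(\zeta)$ near $\zeta$ lies in $D$. Within it, $f$ has a limit at $\zeta$, independent of $\gamma$, and a finite area integral.
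\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(2)]
(a) implies (c) and (d). Take the hulls $\widehat U_j$ of the cones on which $f$ is bounded. By Theorem \ref{star}, they are pseudoconvex Lipschitz subdomains of $\Omega$ on which $f$ is bounded. Apply Theorem \ref{both}, and note that the part of $\Gamma_\gamma(\zeta)$ away from $\zeta$ is relatively compact in $\Omega$.

(c) implies (a), and (d) implies (b). By part (1), some $\Gamma_\gamma(\zeta)$ contains a cone with vertex $\zeta$, on which $\varrho(z-\zeta)^2\asymp|z-\zeta|$. This gives the first implication. If (d) holds, apply the mean value inequality to $\partial_\nu f$ and $\nabla_Tf$ on the balls in \eqref{ball}. It gives $|z-\zeta|\,|\nabla f(z)|\le e_j$ on the part of the cone where $|z-\zeta|\asymp4^{-j}$, with $\sum e_j^2<\infty$. This implies (b).

(b) implies (a). This is the usual sawtooth argument. Fix a ball $B\Subset\Omega$ and $M>0$. Let $E$ be the closed set of $\zeta\in\partial\Omega$ such that $C(\zeta,B)\subset\Omega$ and the integral in (b) over this cone is at most $M$. Let $E_0$ be the set of $\zeta\in E$ such that $\sigma(\{\zeta'\in E:|\zeta'-\zeta|<r\})\ge r^{2n-1}/M$ for all $r<1/M$. By Lebesgue's density theorem, countably many sets $E_0$ cover almost all points satisfying (b).

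Let $B'$ be concentric with $B$ and of half its radius, and put $U=\bigcup_{\zeta\in E_0}C(\zeta,B')$. This is a Lipschitz domain. If $z=\zeta+s(b-\zeta)$ with $\zeta\in E_0$ and $b\in B'$, then $z\in C(\zeta',B)$ whenever $|\zeta'-\zeta|<cs$. Hence
\[
\int_E\mathbf 1_{C(\zeta',B)}(z)\,|z-\zeta'|^{2-2n}\,d\sigma(\zeta')\gtrsim s\gtrsim\dist(z,\partial U).
\]
By Fubini's theorem, $\int_U|\nabla f|^2\dist(\cdot,\partial U)\,dV<\infty$. Theorem \ref{dahl} now gives (a) almost everywhere on $E_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
For $\zeta\in E$ let $D=\widehat U_j$ be a hull of the family that contains $C(\zeta)$. By Theorem \ref{star}, $f|_{U_j}$ extends to $D$, and the extension is bounded under the additional hypothesis. If $\zeta\in D$, take for $\nu$ the direction of the axis of $C(\zeta)$, and all the assertions are clear. Otherwise $\zeta\in\partial D$. Theorem \ref{main}, applied to each of the countably many hulls, gives the assertions for almost every such $\zeta$, with $\nu$ the inner normal of $D$.
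\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), the hulls of the cones lie in the given open set, by Theorem \ref{star}. Apply Theorem \ref{main}(1) to them.

For (b), the set $\Omega\setminus X$ is pseudoconvex, so it contains the hulls of the cones that avoid $X$. Apply Theorem \ref{both} to these hulls.

For (c), suppose that the range of $f$ on some cone at $\zeta$ is not dense. Then for some $c\in\mathbb Q+i\mathbb Q$ the function $g=1/(f-c)$ is bounded, and hence holomorphic, on that cone. For each $c$, the hulls of these cones lie in $\Omega$. On each hull, the bounded extension given by Theorem \ref{star} agrees with the meromorphic function $g$. By Theorem \ref{both}, $g$ has an admissible limit at almost every such $\zeta$, and therefore so does $f$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} S. R. Barker, \emph{Two theorems on boundary values of analytic functions}, Proc. Amer. Math. Soc. 68 (1978), 54--58.
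\bibitem{Ca} A. P. Calder\'on, \emph{On the behaviour of harmonic functions at the boundary}, Trans. Amer. Math. Soc. 68 (1950), 47--54.
\bibitem{CLM} G. Citti, E. Lanconelli and A. Montanari, \emph{Smoothness of Lipschitz-continuous graphs with nonvanishing Levi curvature}, Acta Math. 188 (2002), 87--128.
\bibitem{Co} W. S. Cohn, \emph{Generalized area operators on Hardy spaces}, J. Math. Anal. Appl. 216 (1997), 112--121.
\bibitem{Da} B. E. J. Dahlberg, \emph{Weighted norm inequalities for the Lusin area integral and the nontangential maximal functions for functions harmonic in a Lipschitz domain}, Studia Math. 67 (1980), 297--314.
\bibitem{EK} A. El Kasimi, \emph{Approximation polyn\^omiale dans les domaines \'etoil\'es de $\C^n$}, Complex Variables Theory Appl. 9 (1987), 179--182.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
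\bibitem{HW} R. A. Hunt and R. L. Wheeden, \emph{On the boundary values of harmonic functions}, Trans. Amer. Math. Soc. 132 (1968), 307--322.
\bibitem{Ko} A. Kor\'anyi, \emph{Harmonic functions on Hermitian hyperbolic space}, Trans. Amer. Math. Soc. 135 (1969), 507--516.
\bibitem{Kr} S. G. Krantz, \emph{The boundary behavior of holomorphic functions: global and local results}, arXiv:math/0608650.
\bibitem{Le} L. Lempert, \emph{Boundary behaviour of meromorphic functions of several variables}, Acta Math. 144 (1980), 1--25.
\bibitem{LPW} X. Lv, J. Pau and M. Wang, \emph{Boundedness of area operators on Bergman spaces}, arXiv preprint, March 2021.
\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.
\bibitem{SlT} Z. Slodkowski and G. Tomassini, \emph{Weak solutions for the Levi equation and envelope of holomorphy}, J. Funct. Anal. 101 (1991), 392--407.
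\bibitem{St61} E. M. Stein, \emph{On the theory of harmonic functions of several variables. II. Behavior near the boundary}, Acta Math. 106 (1961), 137--174.
\bibitem{St72} E. M. Stein, \emph{Boundary Behavior of Holomorphic Functions of Several Complex Variables}, Princeton University Press, 1972.
\bibitem{Wi} N. Wiener, \emph{The ergodic theorem}, Duke Math. J. 5 (1939), 1--18.
\bibitem{Wu} Z. Wu, \emph{Area operator on Bergman spaces}, Sci. China Ser. A 49 (2006), 987--1008.
\end{thebibliography}

\end{document}
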